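\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\bx}{\mathbf x}
\newcommand{\by}{\mathbf y}
\newcommand{\bR}{\mathbf R}
\newcommand{\fa}{\mathfrak a}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\curl}{curl}

\begin{document}

\title{Nonlinear Landau damping for the unconfined Vlasov--Maxwell system in 3D}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We establish the asymptotic stability of a class of homogeneous equilibria for the
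Vlasov--Maxwell system with Newtonian transport on $\R^3\times\R^3$. The equilibria are
positive and isotropic, with a regular $|v|^{-4}$ tail. They include the Poisson equilibrium
and its mixtures with a Maxwellian. Small localized perturbations of finite regularity, with
no symmetry, generate global solutions that scatter to free transport. The electric and
magnetic fields decay like $t^{-2+\delta}$ and $t^{-4/3+\delta}$.

The field consists of plasma oscillations, a slowly relaxing magnetic component concentrated
in $|x|\lesssim t^{1/3}$, and light waves whose damping rate vanishes at high frequency.
We treat the first part by moment identities and integration by parts in time, as in the work
of Ionescu and Nguyen on the 2D Vlasov--Poisson system. The second is controlled by bilinear
estimates on lines in space-time, and the third by velocity averaging.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
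\tableofcontents

\section{Introduction}

\subsection{The stability problem}
Consider electrons with distribution $\mu(v)+f(t,x,v)$, moving in their own electromagnetic
field $F=(E,B)$ against a fixed background of ions. Let $c>0$ be the speed of light. The
equations for the perturbation are
\begin{equation}\label{VM}
\begin{gathered}
\partial_tf+v\cdot\nabla_xf+E\cdot\nabla_v\mu=-(E+v\times B)\cdot\nabla_vf,\\
\partial_tE=c^2\curl B-j,\qquad \partial_tB=-\curl E,\qquad \Div E=\rho,\qquad \Div B=0,
\end{gathered}
\end{equation}
where $(x,v)\in\R^3\times\R^3$, $\rho=\int f\,dv$ and $j=\int vf\,dv$. Throughout,
$\jb v=(1+|v|^2)^{1/2}$ and
\begin{equation}\label{mu}
\mu(v)=\jb v^{-4}m(\jb v^{-2}),\qquad m\in C^\infty([0,1]),\qquad m>0,\qquad \int\mu\,dv=1.
\end{equation}
The Poisson equilibrium is the case $m=\pi^{-2}$. A convex combination of it with a centered
Maxwellian also satisfies \eqref{mu}, however small the positive weight of the Poisson part.

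The difficulties can be read from the dispersion relations. For the Poisson equilibrium, the
longitudinal and transverse modes $e^{\lambda t+ik\cdot x}$ satisfy, respectively,
\begin{equation}\label{disp}
(\lambda+|k|)^2+1=0,\qquad (\lambda^2+c^2|k|^2)(\lambda+|k|)+\lambda=0 .
\end{equation}
The roots approach the imaginary axis in three ways.
\begin{itemize}
\item As $k\to0$, both equations have roots $\pm i+O(|k|)$. These are the plasma oscillations.
\item As $k\to0$, the second equation also has a root $\lambda\sim-c^2|k|^3$. It produces a
magnetic field of size $t^{-4/3}$ in the region $|x|\lesssim t^{1/3}$.
\item As $|k|\to\infty$, it has roots near $\pm ic|k|$ with $-\Re\lambda\approx|k|^{-1}$.
Time decay of these waves costs derivatives.
\end{itemize}
The last two have no counterpart in the Vlasov--Poisson system. Because of the second,
$\int^\infty t\|\nabla B(t)\|_{L^\infty}dt$ diverges, so the usual condition for controlling
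the characteristics fails.

\subsection{Previous work}
The local theory of the Vlasov--Maxwell system goes back to \cite{Degond}, among other works,
and global weak solutions were constructed in \cite{DL}. Global solutions with decay are known
near vacuum in the relativistic case \cite{GS}, and near Maxwellians when collisions are
present \cite{Guo,DS}.

For electrostatic models, the collisionless damping predicted by Landau \cite{Landau} was proved
on the torus by Mouhot--Villani \cite{MV}. In the whole space it was proved for screened
interactions in \cite{BMM,HNRscreened}. The unscreened problem was solved near the 3D Poisson
equilibrium by Ionescu--Pausader--Wang--Widmayer \cite{IPWW}, and Nguyen--Wei--Zhang
\cite{NWZ} found a second proof based on moment identities. Ionescu--Nguyen \cite{IN} developed
that approach to reach dimension two. Their paper is our starting point.

For the electromagnetic problem, Han-Kwan--Nguyen--Rousset obtained long time estimates on the
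torus when $c$ is large \cite{HNRlong}. They also analyzed the linearized relativistic system in
$\R^3$, including the slow magnetic branch \cite{HNRlinear}. The linearized system at the
Poisson equilibrium and its electrostatic limit are the subject of Smith \cite{Smith}.
T.~T.~Nguyen \cite{Nguyen} proved nonlinear damping for the Vlasov--Klein--Gordon system, which
has no magnetic field, and described the Vlasov--Maxwell problem as open. We are not aware of an
earlier proof of asymptotic stability of a nonzero homogeneous equilibrium, under general small
localized perturbations, for a collisionless Vlasov--Maxwell system in $\R^3$.

\subsection{Main result}
We write $\bx=(t,x)$, fix $\eta=1/100$, and use the weights
\begin{equation}\label{weights}
r=\jb{t,x},\qquad \ell=\jb t^{1/3}+|x|,\qquad \omega_{p,q}=r^{-p}\ell^{-q},\qquad
w=\omega_{2-\eta,2+\eta}.
\end{equation}
Note that $\ell\approx r^{1/3}+|x|$. All comparisons between weights made below follow from
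$r^{1/3}\lesssim\ell\lesssim r$.

\begin{theorem}[Global existence, decay, and scattering]\label{main}
Let $\mu$ satisfy \eqref{mu}, let $c>0$, and let $0<\delta\le10^{-5}$. There are $N=N(\delta)$
and $\bar\eps>0$ with the following property. Suppose that $\Div E_0=\int f_0\,dv$,
$\Div B_0=0$, and
\begin{equation}\label{data}
\eps_0:=\sum_{|\beta|\le N+3}\Big(\sup_{x,v}\jb{x,v}^{30}|\partial_{x,v}^\beta f_0|
+\sup_x\jb x^{30}|\partial_x^\beta(E_0,B_0)|\Big)\le\bar\eps .
\end{equation}
Then \eqref{VM} has a global classical solution with these data. It is unique among classical
solutions with $F\in L^\infty_{loc}(L^2_x\cap W_x^{1,\infty})$ and
$\jb v^3f\in L^\infty_{loc}L^2_{x,v}$. Moreover:
\begin{itemize}
\item \textbf{Decay of the field.} We have $E=E^{reg}+\cos(t)E^{\cos}+\sin(t)E^{\sin}$ and, for
$|\alpha|\le N/2$ and $*\in\{\cos,\sin\}$,
\begin{equation}\label{mainbounds}
\begin{aligned}
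|\partial_x^\alpha E^{reg}|&\lesssim\eps_0r^{\delta}\omega_{1,3},&
|\partial_x^\alpha B|&\lesssim\eps_0r^{\delta}\omega_{1/3,3},\\
|\partial_x^\alpha E^*|&\lesssim\eps_0r^{\delta}\ell w,&
|\partial_x^\alpha\nabla_{t,x}E^*|&\lesssim\eps_0r^\delta w .
\end{aligned}
\end{equation}
In particular $\|E(t)\|_{L^\infty}\lesssim\eps_0\jb t^{-2+\delta}$ and
$\|B(t)\|_{L^\infty}\lesssim\eps_0\jb t^{-4/3+\delta}$.
\item \textbf{Scattering.} There is $f_\infty\in L^2_{x,v}$ such that
\begin{equation}\label{scat}
\|f(t,x+tv,v)-f_\infty(x,v)\|_{L^2_{x,v}}\lesssim\eps_0\jb t^{-1/6+3\delta}.
\end{equation}
\end{itemize}
\end{theorem}

\begin{remark}
Up to $\delta$, the exponents $2$ and $4/3$ are those produced by the slow root of
\eqref{disp}. The decay of $E_0$ forces the neutrality condition $\iint f_0=0$. If
$\mu+f_0\ge0$, then $\mu+f\ge0$ at all times.

The theorem does not cover the pure Maxwellian or the relativistic system. In \eqref{VM} the
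transverse waves are damped by resonant particles in the tail of $\mu$, whose speed can exceed
$c$. No such particles exist in the relativistic model.
\end{remark}

\subsection{Main ideas of the proof}

\subsubsection{Moments and plasma oscillations}
From \cite{IN}, which builds on \cite{IPWW,NWZ}, we take the following scheme. The linear
response is subtracted from $f$, and the velocity moments of the rest act as sources for the
field. The momentum identity converts the time derivative of the source current into a spatial
derivative and quadratic terms. As a result, the slowly decaying part of the plasma oscillations
has explicit phases $\cos t$, $\sin t$ and slowly varying amplitudes. These phases are then
integrated by parts along characteristics. As in \cite{IN}, the second moment converges because
integration along a ray gains a factor $\jb v^{-1}$.

\subsubsection{The magnetic core}
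A slow particle feels a weak magnetic force, and a fast one spends little time in
$\{|x|\lesssim t^{1/3}\}$. Hence $t|v||\nabla B|$ is integrable along each trajectory, uniformly.
This controls the flow, but it does not give decay of the nonlinear current, since a particle that
crosses the core can be displaced by a distance of order one. We must also use that such
particles are rare. The measure $\jb v^{-4}dv$ is the uniform measure on directions in $\R^4$. We
bound the nonlinear terms by double integrals over a space-time line, reduce these to single
integrals, and average over directions (Lemma~\ref{lines}).

\subsubsection{The highest derivatives}
The linear resolvent loses one derivative in $L^2_{t,x}$. We prove that the nonlinear current
gains one, with a small constant, globally in time. On bounded time intervals this kind of gain is
due to Han-Kwan--Rousset \cite{HR}. For large times we split the current into two operators. The
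first has a kernel that depends on the field only between the two times involved, and it is
strongly smoothing away from the diagonal. The second contains the plasma echoes and has a kernel
that decays in time.

\subsection{Organization}
Section 2 reduces the theorem to two propositions, one for the moments and one for the field.
Section 3 contains the integral estimates and Section 4 the bounds on characteristics. The two
propositions are proved in Sections 5 and 6, and Theorem~\ref{main} in Section 7. Implicit
constants may depend on $\mu,c,\delta,N$, and $\partial^\alpha$ means $\partial_x^\alpha$.

\section{Dynamics of the field and bootstrap setup}

\subsection{Characteristic flow}
Let $F=(E,B)$ be a given field, not necessarily a solution of Maxwell's equations. For fixed
$(t,x,v)$ and $0\le s\le t$, let
\[
\partial_sX_s=V_s,\qquad \partial_sV_s=E(s,X_s)+V_s\times B(s,X_s),\qquad (X_t,V_t)=(x,v),
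\]
and put $Y_s=X_s-x+(t-s)v$ and $W_s=V_s-v=\partial_sY_s$. The flow preserves volume. Since $\mu$
is radial, the solution of the first equation in \eqref{VM} is
\begin{equation}\label{frep}
f(t,x,v)=f_0(X_0,V_0)-\int_0^tE(s,X_s)\cdot\nabla\mu(V_s)\,ds .
\end{equation}

\subsection{Moment quantities}
Define
\begin{equation}\label{Gdef}
G=f+\int_0^tE(s,x-(t-s)v)\cdot\nabla\mu(v)\,ds,\qquad
\bR_n=\int v^{\otimes n}G\,dv,\quad n=0,1,2 .
\end{equation}
Then $(\partial_t+v\cdot\nabla_x)G=-\Div_v\big((E+v\times B)f\big)$. For the fields considered
below, $f$ and $G$ are $O(\jb v^{-6})$; see \eqref{ray}. Integration in $v$ gives
\begin{equation}\label{momid}
\partial_t\bR_0+\Div\bR_1=0,\qquad \partial_t\bR_1+\Div\bR_2=\rho E+j\times B .
\end{equation}

\subsection{The field equation}
Write $\widehat\mu(k)=h(|k|)$. By \eqref{Gdef}, $j=j_{lin}[E]+\bR_1$, where
\begin{equation}\label{jlin}
\widehat{j_{lin}[E]}(t,k)=\int_0^t\big(h(s|k|)I+s|k|h'(s|k|)P_L\big)\widehat E(t-s,k)\,ds .
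\end{equation}
Here $P_L=k\otimes k/|k|^2$, and we set $P_T=I-P_L$. Let $\mathcal MF=(E',B')$ solve the linear
system
\begin{equation}\label{linsys}
\partial_tE'=c^2\curl B'-j_{lin}[E']-\bR_1,\qquad \partial_tB'=-\curl E',\qquad
(E',B')(0)=(E_0,B_0).
\end{equation}
The multiplier in \eqref{jlin} is bounded, so this system is well posed in each $H^n$ on bounded
time intervals. A fixed point of $\mathcal M$ solves \eqref{VM}, because the divergence
constraints propagate.

\subsection{The main bootstrap propositions}
We take $N$ to be a large multiple of $10$ and set $n_0=7N/10$.

\begin{definition}\label{adm}
A continuous field $F$ on $[0,\infty)\times\R^3$ is \emph{$\eps$-admissible} if
$F=F^{lo}+F^{hi}$ and $E^{lo}=E^{slow}+\cos(t)E^{\cos}+\sin(t)E^{\sin}$, with the following
bounds. For $|\alpha|\le N$,
\begin{equation}\label{admlo}
\begin{gathered}
|\partial^\alpha E^*|\le\eps r^\delta\ell w,\qquad
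|\partial^\alpha\nabla_{t,x}E^*|\le\eps r^\delta w,\\
|\partial^\alpha\nabla^nE^{slow}|\le\eps r^\delta(\omega_{1+n/3,3}+w)\quad(n\le2),\qquad
|\partial^\alpha\nabla^nB^{lo}|\le\eps r^\delta\omega_{(1+n)/3,3}\quad(n\le1).
\end{gathered}
\end{equation}
In addition,
\begin{equation}\label{admhi}
|\partial^\alpha F^{hi}|\le\eps w\quad(|\alpha|\le n_0),\qquad
\|\jb t^{-11}F^{hi}\|_{L^2_tH^N\cap L^\infty_tH^{N-1}}\le\eps .
\end{equation}
We write $E^{reg}=E^{slow}+E^{hi}$.
\end{definition}

In the next two statements $n_*$ is an absolute constant, fixed in Section~\ref{secfield}.

\begin{proposition}[Moments]\label{propmom}
Let $N$ be large in terms of $\delta$, and let $\eps_0\le\eps\ll1$. If $F$ is $\eps$-admissible,
then
\begin{align}
|\partial^\alpha(\nabla\bR_0,\nabla\bR_1,\partial_t\bR_1)|&\le\eps_1w
\qquad(|\alpha|\le n_0+n_*),\label{lowsource}\\
\|\jb t^{-11}(\bR_0,\bR_1)\|_{L^2_tH^{N+1}}&\le\eps_1,\label{highsource}
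\end{align}
with $\eps_1=C(\eps_0+\eps^2)$.
\end{proposition}

\begin{proposition}[Field]\label{propfield}
If \eqref{lowsource} and \eqref{highsource} hold with $\eps_1\ge\eps_0$, then $\mathcal MF$ is
$C\eps_1$-admissible.
\end{proposition}

\section{Some preliminary estimates}

In this section $\by=(s,y)$ ranges over $[0,\infty)\times\R^3$. Weights written without an
argument outside an integral are evaluated at $\bx$.

\subsection{Space-time convolutions}

\begin{lemma}\label{conv}
(i) Let $n\in\{2,3\}$, $p>0$, $4-n\le q<3$ and $p+q\le4$. Then
\[
\int\omega_{p,q}(\by)|\bx-\by|^{-n}d\by\lesssim r^\delta\omega_{p,q+n-4}.
\]
The same holds for $n=4$ with the kernel $\jb{\bx-\by}^{-4}$.

(ii) For $4\le n\le8$,
\[
\int w(\by)\,\ell(\bx-\by)^{-n}d\by\lesssim r^\delta(\omega_{(n-3)/3,3}+w).
\]
Both statements remain true if the kernel is multiplied by $\log(2+|\bx-\by|)$.
\end{lemma}

\begin{proof}
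For $0\le q<3$, the integral of $\omega_{p,q}$ over a dyadic shell $\{r(\by)\approx P\}$ is
$O(P^{4-p-q})$.

(i) The shells with $P\ll r$ or $P\gg r$ contribute $O(r^{4-p-q-n}\log(2+r))$. This suffices
because $q+n\ge4$. On the shells $P\approx r$ we integrate first in $s$ and obtain
\[
r^{-p}\int_{|y|\lesssim r}|x-y|^{1-n}(r^{1/3}+|y|)^{-q}dy\lesssim r^{-p}\ell^{4-n-q}\log(2+r).
\]
When $n=4$, $|x-y|$ is replaced here by $\jb{x-y}$.

(ii) Consider first the set where $\ell(\bx-\by)\gtrsim\ell$. Each shell has $w$-mass $O(1)$, and
the kernel is $O((\ell+P^{1/3})^{-n})$ on it. The contribution is
$O(\ell^{-n}\log(2+r))$, and $\ell^{-n}\lesssim\omega_{(n-3)/3,3}$. Where
$\ell(\bx-\by)\ll\ell$, we have $\ell(\by)\approx\ell$ and $r(\by)\approx s+\ell$. Integration in
$y$ leaves
\[
\ell^{-2-\eta}\int_0^\infty\jb{t-s}^{(3-n)/3}(s+\ell)^{-2+\eta}ds .
\]
The range $s+\ell\ll r$ has $t-s\approx r$ and gives $\omega_{(n-3)/3,3}$. The rest gives
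$w\,(r^{(6-n)/3}+\log(2+r))$, and $r^{(6-n)/3}w\lesssim\omega_{(n-3)/3,3}$.

A logarithm in the kernel costs one more factor $\log(2+r)$, since the sums over distant shells
are geometric.
\end{proof}

\subsection{Integrals over lines}
Given $(t,x,v)$, let
\begin{equation}\label{Lambda}
\Lambda=\{(s,x-(t-s)v):0\le s\le2r(\bx)\},\qquad \nu=\frac{|v|}{\jb v}+r(\bx)^{-2/3},
\end{equation}
and let $dl=\jb v\,ds$ be arclength on $\Lambda$. For $\by,\by'\in\Lambda$ we have
$|v||s-s'|\le|y|+|y'|$ and $r(\bx)^{-2/3}s\lesssim s^{1/3}$. Hence
\begin{equation}\label{twopoint}
\nu|\by-\by'|\lesssim\ell(\by)+\ell(\by').
\end{equation}
If $\by\in\Lambda$ and $s\le t$, then $\Lambda$ contains a segment of length $\approx\ell(\by)$
that starts at $\by$ and on which $r$ and $\ell$ vary by bounded factors. Therefore
\begin{equation}\label{pointval}
(\ell\omega_{p,q})(\by)\lesssim\int_\Lambda\omega_{p,q}\,dl .
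\end{equation}

\begin{lemma}\label{lines}
(i) Let $p,p'\in(-1,2)$, and suppose that $q,q',p+q,p'+q'$ all exceed $2$. Then
\[
\int_\Lambda\int_\Lambda\big(\ell(\by)+\ell(\by')\big)\omega_{p,q}(\by)\omega_{p',q'}(\by')\,dl\,dl'
\lesssim\nu^{-n}\int_\Lambda\omega_{p+p',q+q'-2}\,dl
\]
with $n=2$. If $p,p'\in[0,1)$, the bound holds with $n=1$.

(ii) We have
\[
\int_{\R^3}\nu^{-2-\eta}\Big(\int_\Lambda\omega_{5/4,3}\,dl\Big)\frac{dv}{\jb v^4}\lesssim rw .
\]
\end{lemma}

\begin{proof}
(i) By symmetry it is enough to fix $\by'$, with weights $r',\ell'$, and to prove
\[
\int_{\Lambda\cap\{\ell\ge\ell'\}}r^{-p}\ell^{1-q}\,dl\lesssim\nu^{-n}(r')^{-p}(\ell')^{2-q}.
\]
Restrict to $\ell\approx b$, with $b\ge\ell'$ dyadic. By \eqref{twopoint} this set lies in an
interval of length $O(b/\nu)$ containing $\by'$. Along a full line $r\approx r_0+|l-l_0|$ for some
$r_0,l_0$. So for $0\le p<1$ the average of $r^{-p}$ over this interval is $O((r')^{-p})$, and the
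contribution is $O(\nu^{-1}(r')^{-p}b^{2-q})$.

For $1\le p<2$, \eqref{twopoint} gives $r'\lesssim r/\nu$. Thus
$r^{-p}\lesssim(\nu r')^{-1}r^{1-p}$, and the previous case applies. For $-1<p<0$ we use
$r\lesssim r'b/(\nu\ell')$. The sum over $b$ converges in all three cases.

(ii) We use polar coordinates $\by=\bx+l(1,v)/\jb v$, for which $d\by=|l|^3dl\,\jb v^{-4}dv$. Since
$\omega_{5/4,3}\lesssim\omega_{9/8,25/8}$, the left side is at most a multiple of
\[
\int\omega_{9/8,25/8}(\by)\,|\bx-\by|^{-1+\eta}\big(|x-y|+r(\bx)^{-2/3}|\bx-\by|\big)^{-2-\eta}d\by .
\]
The regions $|\bx-\by|\le r/2$ and $|\bx-\by|\ge r/2$ contribute, respectively,
\[
r^{-9/8+\eta}\int\frac{(r^{1/3}+|y|)^{-25/8}}{|x-y|^{2+\eta}}\,dy
\qquad\text{and}\qquad
r^{-1+\eta}\int\frac{\jb y^{-25/8}}{(r^{1/3}+|x-y|)^{2+\eta}}\,dy ,
\]
where $r=r(\bx)$. Both integrals are $O(\ell^{-2-\eta})$.
\end{proof}

\section{Estimates for the characteristics}

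In this section and the next, $F$ is $\eps$-admissible and $\eps$ is small. Let
$n_1=n_0+n_*+10$. We interpolate the two bounds \eqref{admhi} on unit balls in $x$, using
$w^{-1}\lesssim r^4$. This gives
\[
|\partial^\alpha F^{hi}|\lesssim\eps r^{15\vartheta}w\quad(|\alpha|\le n_1),\qquad
\vartheta=\frac{n_1-n_0}{N-3-n_0}.
\]
We fix $N$ so large that $15\vartheta\le2\delta$, and set
\[
e_0=r^{2\delta}\omega_{5/3,1},\quad e_1=r^{2\delta}\omega_{5/3,2},\quad e_2=r^{2\delta}w,\quad
b_0=r^{2\delta}\omega_{1/3,3},\quad b_1=r^{2\delta}\omega_{2/3,3}.
\]
Then, for $|\alpha|\le n_1-2$,
\begin{equation}\label{fieldb}
\begin{gathered}
|\partial^\alpha\nabla^nE|\lesssim\eps e_n\quad(n\le2),\qquad
|\partial^\alpha\nabla^nB|\lesssim\eps b_n\quad(n\le1),\\
|E^{reg}|+\ell^{-1}|E^*|+|\nabla_{t,x}E^*|\lesssim\eps b_0 .
\end{gathered}
\end{equation}
We will use the relations
\begin{equation}\label{rel}
e_0=\ell e_1,\qquad e_1\lesssim\ell e_2,\qquad e_1+b_1\lesssim b_0\lesssim re_1,\qquad
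r^{-2/3}b_n\lesssim e_n\quad(n\le1).
\end{equation}

\subsection{Pointwise bounds for the characteristics}
In integrals with respect to time, weights are evaluated along the trajectory. We write
$r_s,\ell_s$ for the values at $(s,X_s)$, and put
\[
\fa=e_1+|v|b_1,\qquad \gamma=6\delta .
\]

\begin{lemma}\label{traj}
For $0\le s\le\tau\le t$,
\begin{gather}
|W_s|\lesssim\eps,\qquad r_s\lesssim\jb vr_\tau,\qquad |V_s|\lesssim|v|+r_s^{-2/3},\label{basic}\\
\int_0^t\Big(r\fa+b_0+\jb ve_0+r^{1-\gamma}\ell^\gamma(e_0+|v|b_0)\Big)d\tau\lesssim1.\label{ray}
\end{gather}
On the segment joining $X_s$ to $x-(t-s)v$, the weights $r(s,\cdot)$ and $\ell(s,\cdot)$ vary by a
factor $O(\nu^{-4\gamma})$.
\end{lemma}

\begin{proof}
Suppose that $|W_\tau|\le\jb\tau^{-2/3}$ on an interval $[s_0,t]$. On this interval
$r_s\lesssim\jb vr_\tau$, and
\begin{equation}\label{twotraj}
|v|(\tau-s)\le|X_s|+|X_\tau|+C\jb\tau^{1/3}\lesssim\ell_s+\ell_\tau .
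\end{equation}
Thus $\{\tau:\ell_\tau\le b\}$ has diameter $O(b/|v|)$, and $\int|v|\ell^{-q}d\tau\lesssim1$ for
each $q>1$. In \eqref{ray}, every term without a factor $|v|$ is $O(\jb\tau^{-1-2\delta})$, and
every term with this factor is $O(|v|\ell^{-1-6\delta})$. So \eqref{ray} holds on $[s_0,t]$.

Since $|\partial_sW|\lesssim\eps(e_0+|v|b_0+b_0|W|)$, Gronwall's inequality now gives
\[
|W_s|\lesssim\eps\sup_{s\le\tau\le t}r_\tau^{\gamma-1}\lesssim\eps\jb s^{\gamma-1}.
\]
This improves the assumption, so we may take $s_0=0$. It also gives the last bound in
\eqref{basic} when $|v|\le1$. For $|v|\ge1$ that bound is immediate.

By \eqref{twotraj}, $\tau-s\lesssim r_\tau^{1-\gamma}(\ell_s\ell_\tau/\nu)^\gamma$. Using
\eqref{rel}--\eqref{ray} and Young's inequality,
\[
|Y_s|\le C\eps\int_s^t(\tau-s)(e_0+|v|b_0)\,d\tau\le C\eps(\ell_s/\nu)^\gamma
\le\ell_s/4+C\nu^{-2\gamma}.
\]
The final assertion follows, since $r$ and $\ell$ are $1$-Lipschitz in $x$.
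\end{proof}

\subsection{Derivatives and the change of variables}
For $L\in[1,\infty]$ put $\fa_L=\fa+b_0/L$. If $t-s\le L$, Lemma~\ref{traj} gives
\begin{equation}\label{aL}
\int_s^t(1+\tau-s)\fa_L\,d\tau\lesssim1,\qquad
\int_s^t\fa_L\,d\tau\lesssim\frac1L+\min\Big\{\frac1{\jb s},\frac{\jb v}{r_s}\Big\}.
\end{equation}

We will repeatedly use the following fact. Suppose that $\xi(t)=\xi'(t)=0$ and
$|\xi''|\le C\eps(\fa_L|\xi|+b_0|\xi'|)+q$. Then, for $t-s\le L$,
\begin{equation}\label{ode}
|\xi(s)|\lesssim Q(s):=\int_s^t(\tau-s)q\,d\tau,\qquad
|\xi'(s)|\lesssim\int_s^tq\,d\tau+Q(s)\int_s^t\fa_L\,d\tau .
\end{equation}
Indeed, $\int b_0\lesssim1$, so Gronwall's inequality gives
$|\xi'(s)|\lesssim\int_s^t(q+\eps\fa_L|\xi|)$. Integrating once more,
$|\xi(s)|\lesssim Q(s)+\eps\int_s^t(\tau-s)\fa_L|\xi|$. Since $Q$ is nonincreasing, the last term
is absorbed by \eqref{aL}. The argument also applies with an earlier terminal time.

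\begin{lemma}\label{deriv}
Let $L\ge\jb{t-s}$ and $D_L=(\nabla_x,L^{-1}\nabla_v)$. For $1\le|\beta|\le n_1-3$,
\begin{equation}\label{Dbounds}
|D_L^\beta Y_s|\lesssim\eps\int_s^t(\tau-s)\fa_L\,d\tau\lesssim\eps\min\{1,t-s\},\qquad
|D_L^\beta W_s|\lesssim\eps\int_s^t\fa_L\,d\tau .
\end{equation}
The map $v\mapsto X_s$ is a diffeomorphism for $s<t$, and $\nabla_vX_s=-(t-s)(I+O(\eps))$. For
$\varphi\ge0$,
\begin{equation}\label{cov}
\int\varphi(X_s)\frac{dv}{\jb v^3}\lesssim\int\frac{\varphi(y)\,dy}{(t-s+|x-y|)^3}.
\end{equation}
\end{lemma}

\begin{proof}
We argue by induction on $|\beta|$. The derivatives of $X$ of lower positive order are bounded. By
\eqref{basic} and \eqref{aL}, $V$ and its derivatives of lower order are
$O(|v|+r^{-2/3}+L^{-1})$. Multiplied by $b_1$, this is $O(\fa_L)$, by \eqref{rel}. Hence
$\xi=D_L^\beta Y$ satisfies the hypothesis of \eqref{ode} with $q=C\eps\fa_L$, and \eqref{Dbounds}
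follows.

Taking $L=\jb{t-s}$ gives $|\nabla_vY_s|\lesssim\eps(t-s)$, which proves the assertions about
$v\mapsto X_s$. Finally $v=(x-X_s)/(t-s)+O(\eps)$, so \eqref{cov} is a change of variables.
\end{proof}

\subsection{Bounds that use the oscillation}
Let
\[
\Gamma=(Ax+tu)\cdot\nabla_x+(Av+u)\cdot\nabla_v,
\]
where the matrix $A$ and the vector $u$ are constant and have norm at most one. With
$y=x-(t-s)v$, we have
\begin{equation}\label{Gammafree}
\Gamma y=Ay+su=O(r(s,y)),\qquad \Gamma v=O(\jb v).
\end{equation}
For $\by\in\Lambda$ define
\begin{align*}
\mathcal Y(\by)&=\nu^{-1}\int_\Lambda\big(\ell(\by)+\ell(\by')\big)b_0(\by')\,dl',\\
\mathcal Z(\by)&=\int_\Lambda\big(\ell(\by)+\ell(\by')\big)(\nu^{-1}re_1+rb_1)(\by')\,dl' .
\end{align*}
By \eqref{rel}, $\mathcal Y\lesssim\mathcal Z$.

\begin{lemma}\label{refined}
Let $|\alpha|\le n_1-5$, and let $\by\in\Lambda$ be the point at time $s\le t$. Then
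\begin{align}
|\partial^\alpha Y_s|+\ell(\by)|\partial^\alpha W_s|&\lesssim\eps\nu^{-\eta/2}\mathcal Y(\by),\label{Yb}\\
|\Gamma\partial^\alpha Y_s|+\jb v^{-1}\ell(\by)|\Gamma\partial^\alpha W_s|
&\lesssim\eps\nu^{-\eta/2}\mathcal Z(\by).\label{Zb}
\end{align}
\end{lemma}

\begin{proof}
By Lemma~\ref{traj}, moving a product of at most twenty powers of $r^{\pm1},\ell^{\pm1}$ from the
trajectory to $\Lambda$ costs $\nu^{-80\gamma}\lesssim\nu^{-\eta/2}$. We do this without further
comment. We also bound $\tau-s$ by \eqref{twopoint}.

If $\alpha\ne0$, then \eqref{Yb} follows from \eqref{Dbounds} with $L=\infty$, since
$\fa\,d\tau\lesssim b_0\,dl$. For $\alpha=0$ we start from
\[
W_s=-\int_s^t(E+V\times B)\,d\tau,\qquad Y_s=\int_s^t(\tau-s)(E+V\times B)\,d\tau .
\]
We integrate the factors $\cos\tau$ and $\sin\tau$ by parts. By \eqref{fieldb}, the derivative of
$E^*(\tau,X_\tau)$ is $O(\eps\jb vb_0)$. Hence
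\begin{align*}
|W_s|&\lesssim\eps\Big((\ell b_0)(s,X_s)+(\ell b_0)(\bx)+\int_s^t\jb vb_0\,d\tau\Big),\\
|Y_s|&\lesssim\eps\Big((t-s)(\ell b_0)(\bx)+\int_s^t\big(\ell+(\tau-s)\jb v\big)b_0\,d\tau\Big).
\end{align*}
We bound the endpoint terms by \eqref{pointval} and obtain \eqref{Yb}.

For \eqref{Zb}, let $\xi=(\Gamma\partial^\alpha Y)_{|\alpha|\le n_1-5}$. Each term of
$\Gamma\partial^\alpha(E+V\times B)$ contains exactly one factor with $\Gamma$. If this factor is a
derivative of $X$, its coefficient is $O(\eps\fa)$. If it is a derivative of $V$, its coefficient
is $O(\eps b_0)$. In view of \eqref{Gammafree}, we can apply \eqref{ode} with $L=\infty$ and
\[
q\,d\tau\lesssim\eps(r\fa+\jb vb_0)\,d\tau\lesssim\eps(re_1+\nu rb_1)\,dl .
\]
Both $Q(s)$ and $\ell(\by)\int_s^tq\,d\tau$ are bounded by the right side of \eqref{Zb}. Finally
$\jb v^{-1}\ell_s\int_s^t\fa\,d\tau\lesssim1$ by \eqref{aL}.
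\end{proof}

\section{Estimates for the moments $\bR_n$}

In this section we prove Proposition~\ref{propmom}.

\subsection{The pointwise bounds}
Put $g(s,y,u)=E(s,y)\cdot\nabla\mu(u)$. By \eqref{frep} and \eqref{Gdef},
\begin{equation}\label{Grep}
G=f_0(X_0,V_0)-\int_0^t\big[g(s,X_s,V_s)-g(s,x-(t-s)v,v)\big]ds .
\end{equation}
Let $|\alpha|\le n_0+n_*+1$. Applying $\partial^\alpha$ to the bracket gives the same difference
with $\partial_y^\alpha g$ in place of $g$, together with terms that contain at least one
derivative of $Y_s$ or $W_s$. Each factor $\partial^\beta Y_s$ is accompanied by a $y$-derivative
of $g$, and each factor $\partial^\beta W_s$ by a $u$-derivative. All these factors are bounded.

We now apply $\Gamma^i$, $i\in\{0,1\}$. We use \eqref{Gammafree}, the bound
$|\nabla^n\mu|\lesssim\jb v^{-4-n}$, and the mean value theorem for the differences. The result is
bounded by
\[
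\eps\nu^{-\eta/2}\jb v^{-5}\sum_{|\beta|\le|\alpha|}\Big((re_2+e_1)|\partial^\beta Y_s|
+(re_1+e_0)|\partial^\beta W_s|+e_1|\Gamma\partial^\beta Y_s|
+\frac{e_0}{\jb v}|\Gamma\partial^\beta W_s|\Big),
\]
where the weights are evaluated on $\Lambda$. By \eqref{rel} and Lemma~\ref{refined}, this is
$O\big(\eps^2\nu^{-\eta}\jb v^{-5}(re_2\mathcal Y+e_1\mathcal Z)\big)$.

With $z=x-tv$, the same derivatives of $f_0(X_0,V_0)$ are
$O\big(\eps_0\nu^{-\eta}\jb v^{-6}\jb z^{-10}(1+\mathcal Z(0,z))\big)$. We apply \eqref{pointval} to
this term and use $ds=\jb v^{-1}dl$ in the other one. Thus
\begin{equation}\label{Gline}
|\Gamma^i\partial^\alpha G|\lesssim(\eps_0+\eps^2)\nu^{-\eta}\jb v^{-6}
\int_\Lambda\big(\omega_{5/4,3}+re_2\mathcal Y+e_1\mathcal Z\big)dl .
\end{equation}

The right side contains three double integrals. We estimate them by Lemma~\ref{lines}(i), with the
following choices.
\[
\begin{array}{c|l|l|c|l}
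\text{prefactor}&\text{weight at }\by&\text{weight at }\by'&n&\text{resulting weight}\\ \hline
\nu^{-1}&re_2\lesssim\omega_{1-2\eta,2+\eta}&b_0\lesssim\omega_{1/3-2\eta,3}&1&\omega_{4/3-4\eta,3+\eta}\\
\nu^{-1}&e_1\lesssim\omega_{1-2\eta,8/3}&re_1\lesssim\omega_{2/3-2\eta,2+\eta}&1&\omega_{5/3-4\eta,8/3+\eta}\\
1&e_1\lesssim\omega_{5/3-2\eta,2+\eta}&rb_1\lesssim\omega_{-1/3-2\eta,3}&2&\omega_{4/3-4\eta,3+\eta}
\end{array}
\]
Each resulting weight is $O(\omega_{5/4,3})$, and the total loss in each row is $\nu^{-2}$.
Lemma~\ref{lines}(ii) therefore gives
\[
\int\jb v^2\big(|\partial^\alpha G|+|\Gamma\partial^\alpha G|\big)dv\lesssim(\eps_0+\eps^2)\,rw .
\]
After an integration by parts in $v$, this bounds $\partial^\alpha\bR_n$ and
$(Ax+tu)\cdot\nabla\partial^\alpha\bR_n$ for $n\le2$. At a given point, $Ax+tu$ can be any vector
of length $|x|+t$. Hence
\begin{equation}\label{gradR}
|\nabla\partial^\alpha\bR_n|\lesssim(\eps_0+\eps^2)w,\qquad n\le2,\quad|\alpha|\le n_0+n_* .
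\end{equation}

Next, \eqref{frep}, \eqref{cov} and Lemma~\ref{conv}(i) give
\[
|\partial^\alpha(\rho,j)|\lesssim\eps r^{-3}+\eps\int e_0(\by)|\bx-\by|^{-3}d\by
\lesssim\eps r^{-5/3+3\delta}.
\]
For $t\le1$ the term containing $f_0$ is bounded directly from \eqref{data}. Since
$r^{-5/3+3\delta}(e_0+b_0)\lesssim w$, the quadratic terms in \eqref{momid} and their derivatives
are $O(\eps^2w)$. Together with \eqref{gradR}, this bounds $\partial^\alpha\partial_t\bR_1$ and
proves \eqref{lowsource}.

\subsection{A bound for the velocity gradient}
Define
\[
\Omega(t,x,v)=\jb v^{-3}\int_0^t\Big((t-s)e_1+\frac{\jb t}{\jb s}e_0\Big)(s,X_s)\,ds
+\jb t\jb v^{-10}\jb{X_0}^{-10}.
\]

\begin{lemma}\label{Omega}
We have $\jb v^2|\nabla_vf|\lesssim\eps\Omega\lesssim\eps\jb t\jb v^{-4}$, and
\begin{equation}\label{Omegab}
\sup_x\int\Omega(t,x,v)\,dv\lesssim\jb t^{-5/3+3\delta}.
\end{equation}
Moreover $\Omega(\tau,X_\tau,V_\tau)\lesssim\Omega(t,x,v)$ for $\tau\le t$.
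\end{lemma}

\begin{proof}
Lemma~\ref{deriv} and \eqref{aL} give $|\nabla_vX_s|\lesssim t-s$ and
$|\nabla_vV_s|\lesssim\jb t/\jb s$. The first assertion then follows from \eqref{frep} and
\eqref{ray}. The last one follows from the definition.

For \eqref{Omegab} we may assume $t\ge2$, and we use \eqref{cov}. The term containing $X_0$
contributes $O(t^{-2})$. The term containing $e_1$ is bounded by Lemma~\ref{conv}(i) with $n=2$.
The part $s\ge t/2$ of the remaining term is bounded by the same lemma with $n=3$. The part
$s\le t/2$ is at most
\[
Ct\int_0^{t/2}\frac{ds}{\jb s}\int\frac{|y|^{-8/3+2\delta}\,dy}{(t+|x-y|)^3}
\lesssim t^{-5/3+2\delta}\log t.\qedhere
\]
\end{proof}

\subsection{The highest derivatives}
We now prove \eqref{highsource}. Mollification in $x$ preserves admissibility up to a constant, so
we may assume that $F$ is smooth in $x$. Write
\[
\|\cdot\|_{(n)}=\|\jb t^{-11}\cdot\|_{L^2_tH^n},\qquad \Phi=(\partial^\beta F)_{|\beta|\le N}.
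\]
Then $\|\Phi\|_{(0)}\lesssim\eps$ and $\sup_t\|F(t)\|_{L^2}\lesssim\eps$.

Let $\Phi=\sum_K\Phi_K$ be an inhomogeneous Littlewood--Paley decomposition in $x$, with $K\ge1$
dyadic. Suppose that a linear operator $\mathcal T$ satisfies
\begin{equation}\label{LP}
\|\mathcal T\Phi_K\|_{(n)}\lesssim\eps K^{n-1}\|\Phi_K\|_{(0)},\qquad n\in\{0,2\}.
\end{equation}
Then the part of $\mathcal T\Phi_K$ at frequency $K'$ has $\|\cdot\|_{(1)}$ norm at most
$C\eps\min\{K/K',K'/K\}\|\Phi_K\|_{(0)}$. Summation gives $\|\mathcal T\Phi\|_{(1)}\lesssim\eps^2$.

Apply $\partial^\alpha$ with $|\alpha|\le N$ to \eqref{Grep}, multiply by $1$ or $v$, and integrate
in $v$. We must bound the result in $\|\cdot\|_{(1)}$. Call a derivative
$\partial^\beta(X_s,V_s)$ \emph{high} if $|\beta|>N/2$. A term produced by the chain rule contains
at most one high derivative. If it contains one, then $g$ or $f_0$ carries at most $N/2$
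derivatives.
\medskip

\textbf{Step 1: terms from $f_0$ with no high derivative.}
By \eqref{Dbounds}, volume preservation and the Cauchy--Schwarz inequality in $v$, these terms are
$O(\eps_0)$ in $L^\infty_tH^1$. Hence they are $O(\eps_0)$ in $\|\cdot\|_{(1)}$.
\medskip

\textbf{Step 2: terms from $g$ with no high derivative.}
Let $L=\jb{t-s}$. By \eqref{basic} and \eqref{Dbounds}, the terms coming from $g(s,X_s,V_s)$ add up
to
\[
\partial^\alpha E(s,X_s)\cdot\nabla\mu(v)+O(\eps\jb v^{-5})\,\Phi(s,X_s).
\]
The coefficient obeys the same bound after up to $N/10+5$ derivatives $D_L$.

As in \cite{HNRscreened}, we change variables to $u=v-Y_s/(t-s)$, so that $X_s=x-(t-s)u$. By
\eqref{Dbounds}, the map $(x,Lv)\mapsto(x,Lu)$ differs from the identity by a map whose derivatives
of positive order are $O(\eps)$. Also $|u-v|\lesssim\eps$. The leading part therefore cancels the
free term in \eqref{Grep}. What is left is
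\[
\mathcal T\Phi(t,x)=\int_0^t\!\!\int\mathcal K(t,s,x,u)\Phi(s,x-(t-s)u)\,du\,ds,
\qquad |D_L^\beta\mathcal K|\lesssim\eps\jb u^{-4},
\]
for $|\beta|\le N/10+4$.

For $K>1$ we can write $\Phi_K=K^{-1}\Div\widetilde\Phi_K$, where $\widetilde\Phi_K$ has the same
frequency support and comparable norm. So each integration by parts in $u$ gains a factor
$L/((t-s)K)$. For $n\le2$, the $H^n$ norm of the inner integral is at most
\[
C\eps K^n\min\Big\{1,\frac{\jb{t-s}}{(t-s)K}\Big\}^{N/10+2}\|\Phi_K(s)\|_{L^2}.
\]
By Young's inequality in time, the part $t-s\le1$ satisfies \eqref{LP}. The part $t-s\ge1$ has
$H^1$ norm at most $C\eps\int_0^t\|F(s)\|_{H^{9N/10}}ds$. By Hardy's inequality and interpolation,
its contribution to $\|\cdot\|_{(1)}$ is bounded by
\[
C\eps\|\jb t^{-10}F\|_{L^2_tH^{9N/10}}
\lesssim\eps\|F\|_{(N)}^{9/10}\|\jb t^{-1}F\|_{L^2_tL^2}^{1/10}\lesssim\eps^2 .
\]

\textbf{Step 3: terms with a high derivative.}
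Now let $L=\jb t$. The vector $\xi=(\partial^\beta X)_{N/2<|\beta|\le N}$ solves a linear system
\[
\xi''=\mathcal A\xi+\mathcal B\xi'+\mathcal C\,\Phi(\tau,X_\tau),\qquad \xi(t)=\xi'(t)=0 .
\]
The coefficients involve at most $N/2$ derivatives of the field and of the flow. As in
Lemma~\ref{deriv}, for $|\beta|\le4$,
\[
|D_L^\beta\mathcal A|\lesssim\eps\fa_L,\qquad |D_L^\beta\mathcal B|\lesssim\eps b_0,\qquad
|D_L^\beta\mathcal C|\lesssim\jb v .
\]
Thus $\xi(s)=\int_s^t\mathcal G(s,\tau)\mathcal C(\tau)\Phi(\tau,X_\tau)\,d\tau$. Here
$\mathcal G(\cdot,\tau)$ solves the homogeneous system with $\mathcal G=0$ and
$\partial_s\mathcal G=-I$ at $s=\tau$. We claim that
\begin{equation}\label{green}
|D_L^\beta\mathcal G(s,\tau)|\lesssim\tau-s,\qquad
|D_L^\beta\partial_s\mathcal G(s,\tau)|\lesssim1+\frac{\tau-s}{\jb s},\qquad|\beta|\le4 .
\end{equation}
To see this, apply \eqref{ode} with terminal time $\tau$ to $\mathcal G-(\tau-s)I$, and then
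successively to its derivatives. In each case the forcing at time $s'$ is bounded by
\[
C\eps(\tau-s')\fa_L+C\eps b_0\big(1+(\tau-s')/\jb{s'}\big),
\]
and \eqref{green} follows from \eqref{ray} and \eqref{aL}.

In the terms under consideration, $\xi(s)$ has a coefficient $O(\eps\jb v^{-5}e_1)$ and $\xi'(s)$ a
coefficient $O(\eps\jb v^{-6}e_0)$. In the terms from $f_0$, the coefficients of $\xi(0)$ and
$\xi'(0)$ are $O(\eps_0\jb{X_0,v}^{-30})$. We exchange the time integrations and obtain
\[
\mathcal T\Phi(t,x)=\int_0^t\!\!\int\mathcal K(t,\tau,x,v)\Phi(\tau,X_\tau)\,dv\,d\tau,
\qquad |D_L^\beta\mathcal K|\lesssim\eps\,\Omega(\tau,X_\tau,V_\tau),\quad|\beta|\le4 .
\]

By the Cauchy--Schwarz inequality in $v$, volume preservation and Lemma~\ref{Omega},
\begin{align*}
\Big\|\int\Omega(\tau,X_\tau,V_\tau)|\varphi(X_\tau)|\,dv\Big\|_{L^2_x}^2
&\lesssim\Big(\sup_x\int\Omega(t)\,dv\Big)\Big(\sup_x\int\Omega(\tau)\,dv\Big)\|\varphi\|_{L^2}^2\\
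&\lesssim\jb t^{-1}\jb\tau^{-1}\|\varphi\|_{L^2}^2 .
\end{align*}
By Lemma~\ref{deriv}, the matrices $\nabla_xX_\tau$ and $(t-\tau)(\nabla_vX_\tau)^{-1}$ are bounded
together with their $D_L$-derivatives. We may therefore differentiate $n\le2$ times in $x$ and, for
$K>1$, integrate by parts twice in $v$. This gives
\[
\jb t^{-11}\|\mathcal T\Phi_K(t)\|_{H^n}\lesssim\eps K^n\int_0^t\Big(\frac{\jb\tau}{\jb t}\Big)^{10}
\frac1{\jb t}\min\Big\{1,\frac{\jb t}{(t-\tau)K}\Big\}^2\jb\tau^{-11}\|\Phi_K(\tau)\|_{L^2}\,d\tau .
\]
The kernel on the right has integral $O(K^{-1})$ in $\tau$ for fixed $t$, and in $t$ for fixed
$\tau$. Schur's test gives \eqref{LP}. This proves \eqref{highsource} and
Proposition~\ref{propmom}.

\section{Proof of Proposition \ref{propfield}}\label{secfield}

\subsection{The dispersion functions}
The Fourier transform of $\jb v^{-4-2n}$ is a polynomial in $|k|$ times $e^{-|k|}$. It equals
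$\pi^2e^{-|k|}$ for $n=0$, and it is $C^2$ in $k$ for $n\ge1$. Expanding $m$ at $0$ to arbitrary
order, we see that $h$ is a Schwartz function on $[0,\infty)$, with $h(0)=1$ and
$h'(0)=-\pi^2m(0)<0$. The one-dimensional marginal $\mu_1$ of $\mu$ satisfies
$\mu_1(y)\approx\jb y^{-2}$ and $\mu_1'(y)=-2\pi y\mu(y,0,0)$.

With $\kappa=|k|$, define
\[
\sigma=\int_0^\infty e^{-\lambda s}h(s\kappa)\,ds=\int\frac{\mu_1(y)\,dy}{\lambda+i\kappa y},
\qquad Z=-\partial_\lambda\sigma,
\]
\[
\mathcal D_T=\lambda^2+c^2\kappa^2+\lambda\sigma,\qquad \mathcal D_L=\lambda^2(1+Z).
\]
An integration by parts gives $\lambda Z=-\int y\mu_1'(y)(\lambda+i\kappa y)^{-1}dy$. Hence
$\mathcal D_T/\lambda$ and $\lambda(1+Z)$ have positive real part when $\Re\lambda>0$.

From now on $\lambda=i\theta$, with $\theta$ real. The functions $\sigma$ and $Z$ are homogeneous
of degrees $-1$ and $-2$ in $(\theta,\kappa)$. Repeated integration by parts in $s$ shows that they
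are smooth on $\{\kappa\ge0\}\setminus\{0\}$, and that for $|\theta|\ge\kappa$
\begin{equation}\label{expand}
\lambda\sigma=1+h'(0)\kappa/\lambda+O(\kappa^2/\theta^2),\qquad
\lambda^2Z=1+2h'(0)\kappa/\lambda+O(\kappa^2/\theta^2).
\end{equation}
The Plemelj formula gives
\begin{equation}\label{plemelj}
\Re\sigma=\frac\pi\kappa\mu_1(\theta/\kappa)\approx\frac{\kappa}{\theta^2+\kappa^2},
\qquad |Z|\approx\frac1{\theta^2+\kappa^2}.
\end{equation}
For the second relation we used \eqref{expand}, the inequality $\Re(\lambda Z)>0$ for
$\theta\kappa\ne0$, and $\kappa^2Z(0,\kappa)=-\int\mu_1'(y)y^{-1}dy>0$. Thus, for $\kappa>0$,
neither $\mathcal D_T$ nor $1+Z$ vanishes in the closed right half-plane.

We can now solve \eqref{linsys} by the Fourier--Laplace transform and evaluate on the imaginary
axis. We keep the same letters for the transforms, and put $J=\bR_1-E_0$. By \eqref{jlin}, the
symbol of $j_{lin}$ is $\sigma P_T+\lambda ZP_L$. By \eqref{momid} and the constraint on the data,
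$\lambda\bR_0=-ik\cdot J$. We find
\begin{equation}\label{solution}
\begin{gathered}
P_TE'=\frac{-\lambda P_TJ+c^2ik\times B_0}{\mathcal D_T},\qquad
B'=\frac{ik\times J+(\lambda+\sigma)B_0}{\mathcal D_T},\\
P_LE'=-\frac{\lambda P_LJ}{\mathcal D_L}=-\frac{ik\,\bR_0}{\kappa^2(1+Z)} .
\end{gathered}
\end{equation}

Let $\psi=\psi(\theta/\kappa)$ be a smooth cutoff, equal to $1$ for $|\theta|\le\kappa$ and to $0$
for $|\theta|\ge2\kappa$. We split \eqref{solution} using $1=\psi+(1-\psi)$. We write the first
part as multipliers applied to $\nabla J$ and $\nabla\bR_0$, and the second as multipliers applied
to $\lambda J$. Since $\Div B_0=0$, we have $(B_0)_i=\Div(x_iB_0)$. So the terms containing $B_0$
are multipliers applied to $x\otimes B_0$, with one extra factor of $k$.

In physical space, the sources are now of two kinds. Some are functions bounded by $\eps_1w$, by
\eqref{lowsource}. The others are $\delta_0(t)$ or $\delta_0'(t)$ times a function bounded by
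$C\eps_0\jb x^{-20}$. The only source with $\delta_0'$ is the term $-\lambda E_0$ in $\lambda J$.

Fix a small $\kappa_0>0$ and a cutoff $\chi(\kappa)$, equal to $1$ for $\kappa\le\kappa_0/2$ and to
$0$ for $\kappa\ge\kappa_0$. We set $F^{lo}=\chi(|\nabla|)\mathcal MF$ and
$F^{hi}=\mathcal MF-F^{lo}$.

\subsection{Low frequencies}
We write $a\in S(b,d)$ if $|\partial_\theta^n\partial_k^\beta a|\lesssim b\,d^{-n}\kappa^{-|\beta|}$
for all $n,\beta$. Suppose that $a$ has bounded support and lies in $S(\kappa^q/d,d)$, where
$d=|\theta-\theta_0|+\kappa^p$, $p\in\{1,3\}$ and $q\ge0$. Then the kernel of $a$ is
\begin{equation}\label{kernel}
O\big((\jb t^{1/p}+|x|)^{-3-q}\log(2+r)\big).
\end{equation}
Indeed, a dyadic piece in $\kappa$ and $d$ has kernel
$O(\kappa^{3+q}\jb{td}^{-M}\jb{\kappa x}^{-M})$ for every $M$. We sum first over $d\gtrsim\kappa^p$
and then over $\kappa$.

Call a multiplier \emph{regular} if its kernel is $O(r^{-4}\log(2+r))$. Let
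$\mathcal D_0=(\lambda+\kappa)^2+1$. From $E^{lo}$ we subtract the explicit term
\begin{equation}\label{model}
-\chi\,\mathcal D_0^{-1}\lambda J,
\end{equation}
whose kernel is that of $-\mathbf 1_{t>0}\sin(t)\chi(|\nabla|)e^{-t|\nabla|}$. The remaining
multiplier of $\lambda J$ in $E^{lo}$ is $\chi\psi/\mathcal D_0-\chi(1-\psi)\mathcal N$, where
\[
\mathcal N=P_T(\mathcal D_T^{-1}-\mathcal D_0^{-1})+P_L(\mathcal D_L^{-1}-\mathcal D_0^{-1}).
\]
We localize all the remaining multipliers smoothly to four regions.
\smallskip

\emph{Region 1: $|\theta|\le2\kappa$.}
By \eqref{plemelj}, the symbols $\kappa(\lambda+\sigma)$, $\kappa^2(1+Z)$ and $\mathcal D_0$ lie in
$S(1,\kappa)$ and are bounded away from zero. Multipliers in $S(1,\kappa)$ supported in this region
are regular, by \eqref{kernel}.

Let $d=|\theta|+\kappa^3$. Since $\mathcal D_T=c^2\kappa^2+\lambda(\lambda+\sigma)$, we have
$|\Im\mathcal D_T|\approx|\theta|/\kappa$ and $|\mathcal D_T|\ge c^2\kappa^2-C|\theta|/\kappa$. So
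$|\mathcal D_T|\approx d/\kappa$ and $\mathcal D_T^{-1}\in S(\kappa/d,d)$. Moreover
\[
\frac\lambda{\kappa\mathcal D_T}=\frac{1-c^2\kappa^2/\mathcal D_T}{\kappa(\lambda+\sigma)} .
\]
Hence the multipliers for $B$ lie in $S(\kappa/d,d)$, and those for $E$ lie in $S(\kappa^3/d,d)$ up
to regular ones. After $n$ spatial derivatives, these two classes have kernels bounded by
$\ell^{-4-n}$ and $\ell^{-6-n}$, respectively, times a logarithm.
\smallskip

\emph{Region 2: $\kappa\le|\theta|\le1/2$.}
By \eqref{expand} and \eqref{plemelj}, $\lambda\sigma$ and $\lambda^2Z$ are bounded away from zero.
They are close to $1$ unless $|\theta|\lesssim\kappa_0$. For small $\kappa_0$, the symbols
$\mathcal D_T,\mathcal D_L,\mathcal D_0$ therefore lie in $S(1,|\theta|)$ and are bounded away from
zero. Their differences lie in $S(\kappa/|\theta|,|\theta|)$. So do $\mathcal N$ and all the other
multipliers, which are thus regular.
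\smallskip

\emph{Region 3: $1/4\le\pm\theta\le3$.}
Let $d=|\theta\mp1|+\kappa$. By \eqref{expand} and $h'(0)\ne0$, the symbols
$\mathcal D_T,\mathcal D_L,\mathcal D_0$ lie in $S(d,d)$ and have modulus $\approx d$. Their
differences lie in $S(\kappa,d)$. Hence $\mathcal N\in S(\kappa/d^2,d)$, while
$(\theta\mp1)\mathcal N$ and $k\mathcal N$ lie in $S(\kappa/d,d)$. The kernel of this part of
$\mathcal N$ is therefore $e^{\pm it}\mathcal K_\pm$, with
\begin{equation}\label{osckernel}
|\mathcal K_\pm|+r|\nabla_{t,x}\mathcal K_\pm|\lesssim r^{-3}\log(2+r).
\end{equation}
Every other multiplier contains a factor of $k$, lies in $S(\kappa/d,d)$, and is regular.
\smallskip

\emph{Region 4: $|\theta|\ge2$.}
Each multiplier is $\kappa/\theta$ times a smooth function of $(1/\theta,\kappa,k/\kappa)$. For the
multipliers of $\lambda J$, this remains true after multiplication by $\lambda$. Subtracting a
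multiple of $(1+\lambda)^{-1}$ leaves an integrable function of $\theta$. So the kernel in time is
bounded and rapidly decreasing, and the multiplier is regular.
\smallskip

In the first three regions, the factor $\lambda$ in the source $\lambda E_0$ does not change the
symbol classes.

We assign the kernels \eqref{osckernel} and the term \eqref{model} to
$\cos(t)E^{\cos}+\sin(t)E^{\sin}$, and all other electric terms to $E^{slow}$. The kernel of
$\chi(|\nabla|)e^{-t|\nabla|}$ also satisfies \eqref{osckernel} for $t>0$. When the amplitudes of
\eqref{model} are differentiated in time, there is an endpoint term, bounded by
$|\chi(|\nabla|)\partial_t\bR_1|$. It is $O(\eps_1w)$, because $\chi(|\nabla|)$ has a Schwartz
kernel.

Lemma~\ref{conv}(i) with $n=3,4$ now gives the bounds \eqref{admlo} for $E^*$, with $C\eps_1$ in
place of $\eps$. It also bounds the regular terms by $C\eps_1r^\delta w$. Lemma~\ref{conv}(ii)
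gives the bounds for the remaining parts of $E^{slow}$ and $B^{lo}$. The sources supported at
$t=0$ produce terms bounded by $C\eps_0$ times the kernel bounds, and these satisfy \eqref{admlo}
as well. Further spatial derivatives only add factors of $k$.

\subsection{High frequencies}
Let $\kappa\ge\kappa_0/2$. Then $|1+Z|\gtrsim1$, since $1+Z$ does not vanish and $Z\to0$ at
infinity. We have $|\mathcal D_T|\approx\theta^2+\kappa^2$ when $|\theta|/\kappa$ is small or
large. When $|\theta|\approx\kappa$, we have $|\Im\mathcal D_T|\approx1$ by \eqref{plemelj}.

It follows that the multipliers above and their first ten derivatives in $(\theta,k)$ grow at most
like a fixed power of $\kappa$. As $|\theta|\to\infty$, they behave as in Region 4. After
multiplication by $\jb k^{-n_*}$, with $n_*$ a large even absolute constant, their kernels are
$O(r^{-10})$. We put the $n_*$ derivatives on the sources and use
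$w(\by)\lesssim\jb{\bx-\by}^4w(\bx)$. This gives $|\partial^\alpha F^{hi}|\lesssim\eps_1w$ for
$|\alpha|\le n_0$.

For the Sobolev bound we use \eqref{solution} directly, with the second formula for $P_LE'$. The
multipliers of $\bR_0$ and $\bR_1$ are $O(\kappa)$. Those of $E_0$ and $B_0$ are $O(\kappa^2)$ in
$L^2_\theta$. The solution on $[0,T]$ depends only on the sources on $[0,T]$. Hence Plancherel's
theorem gives
\[
\|F^{hi}\|_{L^2(0,T;H^N)}\lesssim\eps_0+\|(\bR_0,\bR_1)\|_{L^2(0,T;H^{N+1})}.
\]
We square this, multiply by $\jb T^{-23}$, and integrate in $T$. The result is
$\|\jb t^{-11}F^{hi}\|_{L^2_tH^N}\lesssim\eps_1$.

At these frequencies the kernel in \eqref{jlin} is uniformly integrable in time. So \eqref{linsys}
gives $\|\jb t^{-11}\partial_tF^{hi}\|_{L^2_tH^{N-1}}\lesssim\eps_1$, and the $L^\infty_tH^{N-1}$
bound follows. This proves \eqref{admhi} with $C\eps_1$ in place of $\eps$, and completes the proof
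of Proposition~\ref{propfield}.

\section{Proof of Theorem \ref{main}}

Choose $\eps=C_0\eps_0$, with $C_0$ large and then $\bar\eps$ small. By Propositions~\ref{propmom}
and \ref{propfield}, $\mathcal M$ maps $\eps$-admissible fields to $\eps$-admissible fields.
\medskip

\textbf{Step 1: a difference estimate.}
Let $f$ and $\tilde f$ solve the Vlasov equation with the same datum and with fields $F$ and
$\tilde F$, where $F$ is admissible. Then
\[
\big(\partial_t+v\cdot\nabla_x+(\tilde E+v\times\tilde B)\cdot\nabla_v\big)(f-\tilde f)
=-(E-\tilde E)\cdot\nabla_v(\mu+f)-v\times(B-\tilde B)\cdot\nabla_vf .
\]
By Lemma~\ref{Omega}, $|\nabla_vf|\lesssim\jb t\jb v^{-6}$. So $\jb v^4\nabla_vf$ and
$\jb v^3\nabla\mu$ are bounded in $L^\infty_xL^2_v$ on $[0,T]$. The magnetic force does not act on
the weight $\jb v^3$. An $L^2$ estimate therefore gives, for $t\le T$,
\begin{equation}\label{diff}
\|(j-\tilde j)(t)\|_{L^2}\lesssim\|\jb v^3(f-\tilde f)(t)\|_{L^2}
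\le C_T\int_0^t\|(F-\tilde F)(s)\|_{L^2}\,ds ,
\end{equation}
where $C_T$ also depends on $\|\tilde E\|_{L^\infty}$.
\medskip

\textbf{Step 2: global existence and uniqueness.}
If both fields are admissible, then \eqref{diff} and \eqref{jlin} give the same bound for
$\bR_1-\tilde\bR_1$. The energy estimate for \eqref{linsys} yields
\[
\|(\mathcal MF-\mathcal M\tilde F)(t)\|_{L^2}\le C_T\int_0^t\|(F-\tilde F)(s)\|_{L^2}\,ds .
\]
Hence the iterates $\mathcal M^n0$ converge in $C([0,T];L^2)$ for every $T$. Taking weak limits of
their components along a subsequence shows that the limit $F$ is $\eps$-admissible. By the last
inequality, $\mathcal MF=F$.

We have $F\in C_tH^{N-2}$, so \eqref{frep} defines a classical solution of \eqref{VM}. The bounds
\eqref{mainbounds} follow from Definition~\ref{adm}. Uniqueness in the stated class follows from
\eqref{diff}, the energy identity for Maxwell's equations, and Gronwall's inequality.
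\medskip

\textbf{Step 3: scattering.}
Integrating \eqref{mainbounds} in $x$, we get
\[
\|E(t)\|_{L^2}\lesssim\eps\jb t^{-3/2+\delta},\qquad \|B(t)\|_{L^2}\lesssim\eps\jb t^{-5/6+\delta}.
\]
By Lemma~\ref{Omega},
\[
\sup_x\int\jb v^2|\nabla_vf|^2\,dv\lesssim\eps^2\jb t\sup_x\int\Omega\,dv
\lesssim\eps^2\jb t^{-2/3+3\delta}.
\]
The Vlasov equation now gives
\[
\big\|\partial_t[f(t,x+tv,v)]\big\|_{L^2_{x,v}}
\lesssim\|E\|_{L^2}+\|F\|_{L^2}\|\jb v\nabla_vf\|_{L^\infty_xL^2_v}
\lesssim\eps\jb t^{-7/6+3\delta}.
\]
The right side is integrable in time. This proves \eqref{scat} and completes the proof of
Theorem~\ref{main}.

\end{document}
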